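\documentclass[12pt,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bp}{\bar\pi}
\newcommand{\ep}{\epsilon}
\newcommand{\pa}{\partial}

\title{Limit Shapes of the Six Vertex Model in the Coexistence Region}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the limit shapes of the ferroelectric 6-vertex model on a torus when the slope lies in the coexistence region, where the surface tension is affine and does not determine them. For all weights with $\Delta>1$ and all such slopes outside countably many curves, the system separates into two stripes of stochastic pure states. The stripes follow the closed geodesic that minimizes an explicit integral. The minimum gives the surface order term of the free energy. Infinitely many winding numbers occur in the phase diagram.
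\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Configurations of the 6-vertex model are families of non-crossing lattice paths, with a weight $a$, $b$ or $c$ at each vertex. Their large scale behavior is governed by the surface tension $\sigma(s,t)$. This is the free energy per site when fractions $s$ and $t$ of the vertical and horizontal edges are occupied. Where $\sigma$ is strictly convex one expects the height function to concentrate near the minimizer of $\iint\sigma$, as it does for dimers \cite{CKP}.

For $\Delta>1$ strict convexity fails. Using the Bethe ansatz, Bukman and Shore \cite{BS} found a lens shaped coexistence region of slopes, on each half of which $\sigma$ is affine. The two critical lines bounding the lens belong to the stochastic 6-vertex model \cite{GS}\cite{BCG}. Reshetikhin and Sridhar \cite{RS} used the degeneration of $\sigma$ on these lines, and a conjectural variational principle, to derive a Burgers type equation for limit shapes on a cylinder with one free end. Aggarwal proved this equation \cite{A2}. He also proved that each slope on a critical line carries exactly one pure state, and that slopes inside the lens carry none \cite{A3}.

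A system whose mean slope is inside the lens must therefore separate into phases. The results above do not say which phases appear, on what scale, or in what pattern. A continuum of pure states is available, and $\iint\sigma$ cannot distinguish between their arrangements.

We answer this question on the torus, for all weights with $\Delta>1$. Let $t=J(s)$ be the upper critical line, let $s<t<J(s)$, and let the torus have size $\alpha L\times\beta L$. To a closed geodesic with period vector $\gamma=(x,y)\in\alpha\ZZ\times\beta\ZZ$, where $x,y\geq0$, assign the cost
\[
\tau_\gamma=\int_0^1\Big(y\,(J(\rho)-t)-x\,(\rho-s)\Big)_+\frac{d\rho}{\rho(1-\rho)}.
\]
Our main result holds for all such slopes outside countably many curves. It says that the logarithm of the partition function equals an explicit bulk term, minus $L\min_\gamma\tau_\gamma$, plus $o(L)$. The torus splits into exactly two stripes parallel to the minimizing geodesic. They carry the two pure states in which the line of slope $x/y$ through $(s,t)$ meets the critical line. One of the interfaces is a shock of the Burgers type equation, and the other is a shock violating the entropy condition. Thus the coexisting phases depend on the aspect ratio of the torus. Their phase diagram has infinitely many regions, and its form near the critical line depends on Diophantine properties of the characteristic direction.

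The closest earlier work concerns exclusion processes. The number $\tau_\gamma$ is the analogue of the Jensen--Varadhan cost of a non-entropic shock \cite{Je}\cite{V}; the corresponding large deviation principle for TASEP was completed in \cite{QT}. Bodineau and Derrida \cite{BD} explained the probability of a low current for TASEP on a ring by a travelling wave with two such interfaces, see also \cite{CGP}. Our setting is different because the torus has no initial time. The partition function is a trace, so the last row has to reproduce the first exactly and the interfaces have to close up. We show that the trace is, up to a factor $e^{o(L)}$, the probability that a certain random map has a fixed point. We then solve the resulting variational problem among all height functions, with no travelling wave ansatz.

Several questions remain open. We do not treat fixed boundary conditions or the fluctuations of the interfaces. On the diagonal $s=t$ we cover only the case in Remark \ref{rem:diag}. Finally, an extrapolation of Example 3 suggests that at a typical slope on the critical line itself, the height function on the torus fluctuates on the scale $L^{2/5}$. We do not prove this.

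The paper is organized as follows. The first section defines the model and its stochastic weights. In the second we describe the model by a random environment and find the large deviations for step boundary conditions. The third section states and proves the main theorems. In the last section we solve the minimization problem in some examples. Appendix A bounds the number of configurations compatible with an environment, and Appendix B bounds the trace from below.

\section{The 6-vertex model}

\subsection{The model on the torus}

\subsubsection{Configurations and Weights}
We put the vertices of the model at the centers of the unit squares of $\ZZ^2/(M\ZZ\times N\ZZ)$ and call these squares \emph{cells}. Integer points are then the faces of the model. The bottom and left edges at a vertex are \emph{incoming}, and the top and right edges are \emph{outgoing}. A \emph{configuration} $\omega$ is a set of occupied edges with as many incoming as outgoing edges at each vertex. We regard it as a family of up-right paths. A vertex has weight $a$ if zero or four of its edges are occupied, $b$ if a single path goes straight, and $c$ if a single path turns. Here $a,b,c>0$.

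Each row of vertical edges contains the same number $k$ of occupied edges, and each column of horizontal edges contains the same number $l$. Let $\Omega(k,l)$ be the set of configurations with given $k$ and $l$, and let $Z_{MN}(k,l)$ be its partition function. Magnetic fields would multiply all weights in $\Omega(k,l)$ by a common factor, so we omit them.

We assume that $\Delta=(a^2+b^2-c^2)/2ab=\cosh\eta$ with $\eta>0$. Then $a>b+c$ or $b>a+c$. Reflecting in a vertical axis and complementing the horizontal edges exchanges the two cases, so we take $a>b+c$.

\subsubsection{The Height Function}
The height function $h:\ZZ^2\to\ZZ$ of $\omega$ is defined up to a constant. It increases by one when we cross a path going right, and decreases by one when we cross a path going up. Otherwise it does not change. On $\Omega(k,l)$ we have
\[
h(x+M,y)=h(x,y)+k,\qquad h(x,y+N)=h(x,y)-l.
\]

\subsection{Stochastic Weights and the Critical Line}
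Put $b_1=e^{-\eta}b/a$ and $b_2=e^{\eta}b/a$. Then $(1-b_1)(1-b_2)=c^2/a^2$, and hence $0<b_1<b_2<1$. The \emph{stochastic weights} are as follows. A single path entering from below goes straight with weight $b_1$ and turns with weight $1-b_1$. For a single path entering from the left the weights are $b_2$ and $1-b_2$. The other two vertices have weight $1$.

Write $W(\omega)$ for the product of these weights, $W(A)$ for its sum over a set $A$, and $\cZ=W(\Omega(k,l))$. In $\Omega(k,l)$ the two kinds of turns are equally numerous, and straight horizontal vertices outnumber straight vertical ones by $lM-kN$. Therefore
\begin{equation}\label{eq:gauge}
Z_{MN}(k,l)=a^{MN}e^{-\eta(lM-kN)}\cZ,
\end{equation}
and the Gibbs measure on $\Omega(k,l)$ is $W/\cZ$.

Define
\[
\kappa=\frac{1-b_1}{1-b_2}>1,\qquad J(\rho)=\frac{\kappa\rho}{1+(\kappa-1)\rho}.
\]
The function $J$ is increasing and strictly concave on $[0,1]$. The \emph{critical lines} are $t=J(s)$ and $s=J(t)$, and the \emph{lens} is the open region between them.

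A \emph{pure state} is a translation invariant ergodic Gibbs measure on the plane. Its slope is the pair of densities of vertical and horizontal occupied edges. By \cite{A1}\cite{A3}, for $0<\rho<1$ there is exactly one pure state of slope $(\rho,J(\rho))$. We denote it by $\mu_\rho$.

\subsection{The Thermodynamic Limit}
Let $M,N,k,l$ depend on a parameter $L\to\infty$ so that
\[
M/L\to\alpha>0,\quad N/L\to\beta>0,\quad k/M\to s,\quad l/N\to t,\qquad s<t<J(s).
\]
The other half of the lens is obtained by exchanging the coordinate axes. Write $\PP_L$ for the Gibbs measure on $\Omega(k,l)$, and put $\Gamma=\alpha\ZZ\times\beta\ZZ$.

We use the $\ell^1$ norm $|\cdot|$ and the coordinatewise order on $\RR^2$. Let $X$ be the space of $1$-Lipschitz functions on $\RR^2$ vanishing at $0$. It is compact for locally uniform convergence. Extend $h$ bilinearly to each cell. The \emph{normalized height function} is $h_L(v)=(h(Lv)-h(0))/L$, and it belongs to $X$. For $w=(x,y)$ put
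\[
\bp(w)=sx-ty,\qquad \pi_\rho(w)=\rho x-J(\rho)y.
\]
These are the linear height functions with the mean slope and with the slope of $\mu_\rho$.

The letters $c_0$ and $C$ denote positive constants which may change from line to line. An event is \emph{negligible} if, for every $A$, its probability is $O(e^{-AL})$.

\section{The Stochastic Model in a Random Environment}

\subsection{Compatible Configurations}
Attach to each cell two coins $\xi_1,\xi_2\in\{0,1\}$ with means $b_1,b_2$, all coins being independent. We write $\PP$ and $\EE$ for their law and expectation. A configuration is \emph{compatible} with the coins if in each cell a single path from below goes straight exactly when $\xi_1=1$, and a single path from the left goes straight exactly when $\xi_2=1$. The probability of this is $W(\omega)$, so
\begin{equation}\label{eq:count}
W(A)=\EE\,\#\{\omega\in A:\ \omega\text{ is compatible}\}.
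\end{equation}

In a rectangle the incoming boundary edges determine a unique compatible configuration, and this map preserves inclusion. In particular the number $\cN$ of compatible configurations on the torus is at most $2^{M+N}$. The following much better bound is proved in Appendix \ref{app:count}.

\begin{lemma}\label{lem:count}
For every $\ep>0$ the event $\cN\geq e^{\ep L}$ is negligible.
\end{lemma}

For integer points $u\leq v$, consider the compatible configuration in the rectangle $[u,v]$ with \emph{step} boundary conditions: all incoming edges on the left are occupied and all those at the bottom are empty. Let $G(u,v)$ be its height difference $h(v)-h(u)$, and put $G(w)=G(0,w)$. The function $G$ is $1$-Lipschitz, and $-y\leq G(x,y)\leq\min(0,x-y)$. On the torus we only use rectangles of size at most $M\times N$, so that their coins are independent.

The law of large numbers \cite[Theorem 1.1]{BCG} states that if $w_n/n\to w\geq0$, then
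\begin{equation}\label{eq:lln}
G(w_n)/n\to g(w):=\min_{0\leq\rho\leq1}\pi_\rho(w)\qquad\text{in probability.}
\end{equation}

\subsection{An Approximate Hopf--Lax Formula}
For a rectangle $R$, let $\pa R$ be the union of its left and bottom sides.

\begin{lemma}\label{lem:HL}
Let $R$ be a lattice rectangle with upper right corner $v$ and semiperimeter $n$. For a compatible height function $h$ in $R$ put
\[
D(h)=h(v)-\max_{u\in\pa R\cap\ZZ^2}\big(h(u)+G(u,v)\big).
\]
\begin{enumerate}
\item[(a)] Always $D(h)\geq0$.
\item[(b)] For $d\geq1$, outside an event of probability $C4^ne^{-c_0d^2}$, every compatible $h$ satisfies $D(h)\leq d\lceil\log_2(n+1)\rceil$.
\end{enumerate}
\end{lemma}

For $n=O(L)$ we take $d=L^{2/3}$. Then $D(h)=o(L)$ for all $h$ at once, outside a negligible event. Part (a) implies that $G(u,v)\geq G(u,u')+G(u',v)$ for $u\leq u'\leq v$.

A superadditivity of this kind was found in \cite{DL}, and related approximate comparisons appear in \cite{ACH}. For TASEP the formula is exact \cite{Se}. The use of a blocking measure in the proof follows \cite{BaSe}.

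\begin{proof}
Traverse $\pa R$ from its upper left end to its lower right end. The increments of a height function along this path are the occupation numbers of the incoming edges.

Suppose first that $h,h'$ are compatible height functions whose configurations satisfy $\omega\subset\omega'$. Let $h''$ be the compatible height function with boundary values $\max(h,h')$. Then $\omega\subset\omega''\subset\omega'$. We claim that $m=h''(v)-\max(h(v),h'(v))$ satisfies
\begin{equation}\label{eq:merge}
m\geq0,\qquad \PP(m\geq d)\leq Ce^{-c_0d^2}.
\end{equation}

Move the boundary path across $R$ one cell at a time, with its ends fixed, until it passes through $v$. At each stage $h'-h$ is nondecreasing along the path. If $h'-h$ does not take opposite signs at the two ends, then $m=0$. Otherwise $h''=h$ at the first end and $h''=h'$ at the second. In this case list the edges of $\omega'\setminus\omega$ crossed by the path, writing $1$ for those in $\omega''$ and $0$ for the others. The initial word is $0\cdots01\cdots1$. In the final word, $h''(v)-h(v)$ is the number of ones before $v$, and $h''(v)-h'(v)$ is the number of zeros after $v$. So $m\geq0$, and the final word has at least $m^2$ inversions.

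The word can change only in a cell which is empty in $\omega$ and full in $\omega'$. There $01$ becomes $10$ with probability $b_1$, and $10$ becomes $01$ with probability $b_2$. Neither $\omega$ nor $\omega'$ uses the coins of such a cell, so given $(\omega,\omega')$ these moves form a Markov chain. Each move preserves the measure which gives mass $(b_1/b_2)^j$ to a word with $j$ inversions. This measure dominates the initial distribution, and hence also the final one. The number of words with $j$ inversions is at most the number of partitions of $j$, which is $e^{O(\sqrt j)}$. This proves \eqref{eq:merge}.

Now fix the boundary values of $h$. For an interval $K$ of integer points of $\pa R$, let $h_K$ be the compatible height function which equals $h$ on $K$, has increments $1$ before $K$, and has increments $0$ after $K$. Then $h_{\pa R}=h$ and $h_{\{u\}}(v)=h(u)+G(u,v)$. If $K'$ immediately follows $K$, then $(h_K,h_{K'},h_{K\cup K'})$ is a triple $(h,h',h'')$ as above. Merge the $n+1$ single points along a binary tree of depth $\lceil\log_2(n+1)\rceil$. Both statements follow from \eqref{eq:merge}, the second by a union bound over $n$ merges and $2^n$ boundary conditions.
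\end{proof}

\subsection{Large Deviations for Step Boundary Conditions}
For $w\geq0$ and $r\in\RR$ define
\[
I(w,r)=\int_0^1\big(r-\pi_\rho(w)\big)_+\,\frac{d\rho}{\rho(1-\rho)}\ \in[0,\infty].
\]
As a function of $(w,r)$, it is positively homogeneous and subadditive. It is lower semicontinuous by Fatou's lemma. It vanishes exactly when $r\leq g(w)$, and it is finite exactly when $r\leq\min(0,x-y)$, where $w=(x,y)$.

\begin{proposition}\label{prop:LD}
Let $w_n$ be integer vectors with $w_n/n\to w=(x,y)$, where $x,y>0$.
\begin{enumerate}
\item[(a)] For every integer vector $w'\geq0$ and every $r$, we have $\PP(G(w')\geq r)\leq e^{-I(w',r)}$.
\item[(b)] If $r_n/n\to r$ and $g(w)<r<\min(0,x-y)$, then $\PP(G(w_n)\geq r_n)\geq e^{-nI(w,r)-o(n)}$.
\item[(c)] For $\ep>0$ and large $n$, we have $\PP\big(G(w_n)\leq n(g(w)-\ep)\big)\leq e^{-c_0n^2}$.
\end{enumerate}
\end{proposition}

Identity \eqref{eq:EJS} below, and its use in (a), are due to Landon and Sosoe \cite{LS}, following \cite{EJS}. The method for (b) goes back to \cite{Se}, and the method for (c) to \cite{K}.

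\begin{proof}
(a) Put $\rho(\nu)=e^\nu/(1+e^\nu)$, so that $d\nu=d\rho/\rho(1-\rho)$ and $J(\rho(\nu))=\rho(\nu+\log\kappa)$. For $\theta\geq0$ define the linear function
\[
Q_{\theta,\nu}(w)=\int_\nu^{\nu+\theta}\pi_{\rho(\nu')}(w)\,d\nu'.
\]
Since $\pi_\rho(w)$ is convex in $\rho$, the set where it is less than $r$ is an interval. Hence
\begin{equation}\label{eq:sup}
I(w,r)=\sup_{\theta\geq0,\ \nu\in\RR}\big(\theta r-Q_{\theta,\nu}(w)\big).
\end{equation}

Let the incoming edges of the quadrant be independent, with density $\rho=\rho(\nu)$ at the bottom and $J=J(\rho)$ on the left, and let $h(0)=0$. Each cell preserves this product measure, because $\rho(1-J)(1-b_1)=(1-\rho)J(1-b_2)$. So the number $n_{\rm top}$ of paths leaving $[0,w']$ through the top is binomial with parameter $\rho$. Also $n_{\rm top}=h(w')+n_{\rm left}$, where $n_{\rm left}$ counts the paths entering on the left.

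A Bernoulli variable with mean $\rho(\nu)$ has exponential moment $\exp\int_\nu^{\nu+\theta}\rho(\nu')d\nu'$, and tilting it changes the mean to $\rho(\nu+\theta)$. In $\EE e^{\theta n_{\rm top}}$, absorb the factor $e^{\theta n_{\rm left}}$ into the law of the left boundary. We find that for densities $\rho(\nu)$ at the bottom and $J(\rho(\nu+\theta))$ on the left,
\begin{equation}\label{eq:EJS}
\EE\,e^{\theta h(w')}=e^{Q_{\theta,\nu}(w')}\qquad\text{for all integer }w'\geq0.
\end{equation}
By Lemma \ref{lem:HL}(a), $G(w')\leq h(w')$. Markov's inequality and \eqref{eq:sup} give (a).

(b) Let $\theta>0$. By superadditivity, independence and the Lipschitz property, the limit
\[
\Psi_\theta(w)=\lim_{n\to\infty}\tfrac1n\log\EE\,e^{\theta G(w_n)}
\]
exists for all $w\geq0$ and is homogeneous. By \eqref{eq:EJS}, $\Psi_\theta\leq Q_{\theta,\nu}$ for all $\nu$.

Fix $\nu$ and apply Lemma \ref{lem:HL}(b) to the height function in \eqref{eq:EJS}, in the square $R=[0,v]$ with $v=(n,n)$. The boundary values are independent of the coins, so
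\[
e^{Q_{\theta,\nu}(v)}\leq e^{o(n)}\sum_{u\in\pa R\cap\ZZ^2}e^{Q_{\theta,\nu}(u)}\,\EE\,e^{\theta G(v-u)}.
\]
Take the largest term, and let $w^*\neq0$ be a limit point of $(v-u)/n$. Then $\Psi_\theta(w^*)=Q_{\theta,\nu}(w^*)$. It follows that $\nu$ minimizes $\nu'\mapsto Q_{\theta,\nu'}(w^*)$, and so $\pi_{\rho(\nu)}(w^*)=\pi_{\rho(\nu+\theta)}(w^*)$. This equation defines a single ray. Thus $\Psi_\theta=Q_{\theta,\nu}$ on that ray.

Now take $r'$ slightly larger than $r$. Let $\rho(\nu)<\rho(\nu+\theta)$ be the two solutions of $\pi_\rho(w)=r'$. Then $w$ lies on the corresponding ray, and
\[
\Psi_\theta(w)=Q_{\theta,\nu}(w)=\theta r'-I(w,r').
\]
For $r''\neq r'$ the integrand of $I(w,r'')$ is positive on a different set, so $\theta r''-I(w,r'')<Q_{\theta,\nu}(w)$. By (a) and lower semicontinuity, the event $|G(w_n)/n-r'|\geq\delta$ contributes an exponentially small fraction of $\EE e^{\theta G(w_n)}$. The complementary event therefore has probability at least $\exp(-nI(w,r')-n\theta\delta-o(n))$. Let $\delta\to0$ and then $r'\downarrow r$.

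(c) Let $w'=(x',y')=\lfloor Kw\rfloor$. By \eqref{eq:lln}, $\EE G(w')\geq K(g(w)-\ep/4)$ for large $K$. For $0\leq i<\delta n/K$, consider the chain of $\lfloor(1-2\delta)n/K\rfloor$ translates of $[0,w']$ placed corner to corner, starting at $(ix',0)$. These rectangles lie in $[0,w_n]$ and have no common cells.

Take $\delta$ small and $K$ large. By superadditivity, $G(w_n)$ is at least the sum of $G$ over any one chain, minus $\ep n/4$. The event in (c) therefore forces each of these independent sums to be at least $\ep n/4$ below its mean. Hoeffding's inequality gives a factor $e^{-c_0n}$ for each chain.
\end{proof}

\section{Limit Shapes in the Coexistence Region}

\subsection{The Variational Problem}
For $\gamma=(x,y)\in\Gamma$ with $\gamma\geq0$ and $\gamma\neq0$, put
\begin{equation}\label{eq:tau}
\tau_\gamma=I(\gamma,\bp(\gamma)),\qquad \tau=\min_\gamma\tau_\gamma.
\end{equation}
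This is the integral from the introduction. It is finite exactly when
\begin{equation}\label{eq:cone}
\frac{1-t}{1-s}\leq\frac xy\leq\frac ts.
\end{equation}
Since $s<t$, such vectors exist.

We have $\bp(w)-\pi_\rho(w)=(s-\rho)x+(J(\rho)-t)y$ for $w=(x,y)$. Both coefficients are positive for $\rho$ slightly less than $s$. Hence for $w\geq0$
\begin{equation}\label{eq:coercive}
g(w)\leq\bp(w)-c_0|w|,\qquad I(w,r)\geq c_0|w|-C|r-\bp(w)|.
\end{equation}
So the minimum in \eqref{eq:tau} is attained and positive. By homogeneity every minimizer is a primitive vector of $\Gamma$.

Call the slope $(s,t)$ \emph{regular} if some minimizer satisfies \eqref{eq:cone} with strict inequalities. Call it \emph{generic} if in addition the minimizer is unique. All slopes outside countably many curves are generic, see Section \ref{sec:phase}.

Let $\gamma$ be primitive and satisfy \eqref{eq:cone}. The equation $\pi_\rho(\gamma)=\bp(\gamma)$ has two solutions $\rho_-<s<\rho_+$ in $[0,1]$. Define $\lambda$ by $s=\lambda\rho_-+(1-\lambda)\rho_+$, and put
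\begin{equation}\label{eq:stripe}
f_\gamma(v)=\max_{\gamma'\in\Gamma}\Big(\bp(\gamma')+\min_\pm\pi_{\rho_\pm}(v-\gamma')\Big).
\end{equation}
The function $f_\gamma-\bp$ is a sawtooth on $\RR^2/\Gamma$, constant in the direction $\gamma$. The torus is divided into two stripes with area fractions $\lambda$ and $1-\lambda$. On them $f_\gamma$ has the gradients of $\pi_{\rho_-}$ and $\pi_{\rho_+}$. Let $\cM\subset X$ be the set of all translates $f_\gamma(\cdot+u)-f_\gamma(u)$, for all minimizers $\gamma$.

\begin{theorem}[Free energy]\label{thm:Z}
If $(s,t)$ is regular, then
\[
\log Z_{MN}(k,l)=MN\log a-\eta\,(lM-kN)-\tau L+o(L).
\]
\end{theorem}

\begin{theorem}[Limit shape]\label{thm:shape}
If $(s,t)$ is regular, then for every neighborhood $V$ of $\cM$ there is $c_0>0$ such that $\PP_L(h_L\notin V)\leq e^{-c_0L}$ for large $L$. If $(s,t)$ is generic with minimizer $\gamma$, then $h_L$ converges in law to $f_\gamma(\cdot+u)-f_\gamma(u)$, with $u$ uniform on $\RR^2/\Gamma$.
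\end{theorem}

\begin{theorem}[Local statistics]\label{thm:local}
If $(s,t)$ is generic, then $\PP_L$ converges locally to $\lambda\mu_{\rho_-}+(1-\lambda)\mu_{\rho_+}$.
\end{theorem}

\subsection{The Upper Bound}
For $f\in X$ define
\[
S(f)=\sup_U\ \liminf_{L\to\infty}\ -\frac1L\log\PP\big(\text{some compatible }\omega\in\Omega(k,l)\text{ has }h_L\in U\big),
\]
where $U$ runs over the neighborhoods of $f$.

\begin{proposition}\label{prop:upper}
If $S(f)\leq\tau$, then $S(f)=\tau$ and $f\in\cM$.
\end{proposition}

The proof follows optimal paths backwards until they close up, as in Aubry--Mather theory. Costs are added along disjoint paths in the spirit of \cite{DDV}.

\begin{proof}
\emph{Step 1: consequences of $S(f)<\infty$.} The function $f-\bp$ is $\Gamma$-periodic, since otherwise some neighborhood of $f$ contains no $h_L$ for large $L$. By Lemma \ref{lem:HL}(a) and Proposition \ref{prop:LD}(c),
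\begin{equation}\label{eq:super}
f(v)-f(u)\geq g(v-u)
\end{equation}
when $v-u$ is small and has positive coordinates. By subdivision and continuity, \eqref{eq:super} holds for all $u\leq v$.

\emph{Step 2: local costs.} Write $I_f(u,v)=I(v-u,f(v)-f(u))$ for $u\leq v$. This function is lower semicontinuous, and $I_f(u,v)\leq I_f(u,u')+I_f(u',v)$ for $u\leq u'\leq v$.

Divide the plane into boxes $(i\alpha/n,(i+1)\alpha/n]\times(j\beta/n,(j+1)\beta/n]$. For $v\in\RR^2$, let $R(v)$ be the rectangle spanned by $v$ and the lower left corner of its box. Put
\[
e(v)=\min_{u\in\pa R(v)}I_f(u,v).
\]
We claim that
\begin{equation}\label{eq:sum}
\sum_ie(v_i)\leq S(f)\qquad\text{if the boxes of the }v_i\text{ are distinct modulo }\Gamma.
\end{equation}

Apply the map $(x,y)\mapsto(\lfloor xM/\alpha\rfloor,\lfloor yN/\beta\rfloor)$ to the corners of the $R(v_i)$. This gives lattice rectangles $\hat R_i$, with upper right corners $\hat v_i$, which have no common cell on the torus. Suppose a compatible $h_L$ is within $\delta$ of $f$ near the $R(v_i)$. By Lemma \ref{lem:HL}(b), outside a negligible event there are integer points $u_i\in\pa\hat R_i$ with
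\[
G(u_i,\hat v_i)\geq L\big(f(v_i)-f(u_i/L)-3\delta\big).
\]
There are polynomially many choices of the $u_i$, and for each choice these events are independent. Apply Proposition \ref{prop:LD}(a), let $L\to\infty$, and then let $\delta\to0$. Lower semicontinuity of $I$ gives \eqref{eq:sum}.

\emph{Step 3: backward paths.} Fix $v$. Put $v_0=v$, and let $v_{i+1}$ be a point attaining the minimum in $e(v_i)$. At each step the two indices of the box do not increase, and at least one of them decreases. Let $j'$ be the first index for which the box of $v_{j'}$ agrees modulo $\Gamma$ with that of an earlier point $v_j$. Then
\[
v_j-v_{j'}=\gamma_n+O(1/n),\qquad \gamma_n\in\Gamma,\quad\gamma_n\geq0,\quad\gamma_n\neq0.
\]
Call $v_j,\dots,v_{j'}$ the \emph{cycle}. By \eqref{eq:sum},
\begin{equation}\label{eq:path}
I_f(v_j,v)+I_f(v_{j'},v_j)\leq\sum_{i<j'}e(v_i)\leq S(f)\leq\tau.
\end{equation}

Since $f-\bp$ is bounded, \eqref{eq:coercive} shows that $v-v_{j'}$ is bounded as $n\to\infty$. Pass to a subsequence along which $\gamma_n=\gamma$ and $v_j\to u$. Then $v_{j'}\to u-\gamma$, and $I_f(u-\gamma,u)=\tau_\gamma\geq\tau$ by periodicity. Taking the limit in \eqref{eq:path}, we see that $S(f)=\tau$, that $\gamma$ is a minimizer, and that $I_f(u,v)=0$. With \eqref{eq:super} this gives
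\begin{equation}\label{eq:tail}
f(v)=f(u)+g(v-u).
\end{equation}

Let $u'$ be a limit point of points of the cycle. Splitting the cycle at these points gives $I_f(u-\gamma,u')+I_f(u',u)\leq\tau_\gamma$. Put
\[
F(\rho)=\bp(\gamma)-\pi_\rho(\gamma),\qquad F_1(\rho)=f(u)-f(u')-\pi_\rho(u-u'),\qquad F_2=F-F_1.
\]
The inequality forces $(F_1)_++(F_2)_+=F_+$ identically. Hence $F_1,F_2\geq0$ on $(\rho_-,\rho_+)$. Since $F(\rho_\pm)=0$, we get $F_1(\rho_\pm)=0$. These two equations say that $u-u'$ is parallel to $\gamma$ and that $f(u)-f(u')=\bp(u-u')$.

The steps of the cycle have length $O(1/n)$. So the cycle converges to the whole segment from $u-\gamma$ to $u$, and $f-\bp$ is constant on the closed geodesic $\cR=u+\RR\gamma+\Gamma$.

\emph{Step 4: there is only one geodesic.} Carry out Step 3 for one starting point, obtaining $\cR$. For any other starting point carry it out along a further subsequence, obtaining $\cR'$ with period vector $\gamma'$. Suppose $\cR'\neq\cR$. Then a part of the second cycle converges to a segment at positive distance from $\cR$, whose endpoints differ by $\ep\gamma'$ for some $\ep>0$. For large $n$, the boxes of this part are distinct modulo $\Gamma$ from those of the first cycle. The sum of $e$ over both is at least $\tau+\ep\tau-o(1)$, contradicting \eqref{eq:sum}. Thus for every $v$, equation \eqref{eq:tail} holds with some $u\in\cR$, $u\leq v$.

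\emph{Step 5: the shape.} Translate so that $0\in\cR$ and $f=\bp$ on $\cR$. By \eqref{eq:super} and \eqref{eq:tail},
\[
f(v)=\max_{u\in\cR,\ u\leq v}\big(\bp(u)+g(v-u)\big).
\]
Consider one line $\gamma'+\RR\gamma$ of $\cR$, where $\gamma'\in\Gamma$. We have $g\leq\pi_{\rho_\pm}$, and $\pi_{\rho_\pm}=\bp$ on $\RR\gamma$. So the maximum over this line is at most $\bp(\gamma')+\min_\pm\pi_{\rho_\pm}(v-\gamma')$.

The characteristic vectors $w_\pm=(J'(\rho_\pm),1)$ satisfy $g(w_\pm)=\pi_{\rho_\pm}(w_\pm)$. They point to opposite sides of the line, because for $\gamma=(x,y)$ concavity gives $J'(\rho_+)<x/y<J'(\rho_-)$. Hence $v-u$ is a nonnegative multiple of one of them for some $u$ on the line, and the bound is attained. Therefore $f=f_\gamma$.
\end{proof}

\subsection{The Lower Bound}
Let $\cH$ be the set of functions $h:\ZZ\to\ZZ$ with increments $0$ or $1$ and $h(x+M)=h(x)+k$. It is closed under pointwise maxima and minima. Let $T(h,h')$ be the stochastic weight of the row of cells with heights $h$ below and $h'$ above, and let it be zero if there is no such row. This is the transfer matrix acting on heights. The next lemma, proved in Appendix \ref{app:trace}, produces configurations on the torus from two inequalities on the cylinder.

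\begin{lemma}\label{lem:trace}
Let $0<k<M$. For any $h^+,h^-\in\cH$ put
\[
A_+=\sum_{h'\geq h^+-l}T^N(h^+,h'),\qquad A_-=\sum_{h'\leq h^--l}T^N(h^-,h').
\]
Then $\cZ\geq c_0\,(1-b_1^k)^{2N}M^{-6}N^{-4}A_+A_-$, where $c_0$ depends only on $b_1,b_2$.
\end{lemma}

\begin{proposition}\label{prop:lower}
If $(s,t)$ is regular, then $\cZ\geq e^{-\tau L-o(L)}$.
\end{proposition}

\begin{proof}
As in \eqref{eq:count}, $T^N(h,h')$ is the expected number of compatible configurations on the cylinder of $N$ rows with heights $h$ at the bottom and $h'$ at the top. For any coins and any $h$ at least one compatible configuration exists. Indeed, going once around a row defines a monotone map of the state of a horizontal edge, and such a map has a fixed point. So $A_\pm$ is at least the probability that all compatible configurations starting from $h^\pm$ satisfy the corresponding inequality.

\emph{The bound on $A_+$.} Let $\gamma=(p\alpha,q\beta)$ be a minimizer with strict inequalities in \eqref{eq:cone}. For $0\leq i\leq pq$ put
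\[
u_i=\big(\lfloor iM/q\rfloor,\lfloor iN/p\rfloor\big),\qquad r_i=\Big\lfloor \frac{i\,(pk-ql)}{pq}\Big\rfloor.
\]
The rectangle $[u_i,u_{i+1}]$ occupies position $(i\bmod q,\ i\bmod p)$ in a $q\times p$ subdivision of the torus. These positions are distinct because $p$ and $q$ are coprime. By independence and Proposition \ref{prop:LD}(b), the event
\[
G(u_i,u_{i+1})\geq r_{i+1}-r_i\qquad\text{for all }0\leq i<pq
\]
has probability at least $e^{-\tau L-o(L)}$.

Write $u_{jp}=(x_j,jN)$. Let $h^+$ be the smallest element of $\cH$ such that
\begin{equation}\label{eq:tips}
h^+(x_j)\geq r_{jp}+jl\qquad(0\leq j\leq q).
\end{equation}
The conditions for $j=0$ and $j=q$ are equivalent. On the event above, apply Lemma \ref{lem:HL}(a) in the $p$ rectangles between $u_{jp}$ and $u_{(j+1)p}$, shifted down by $jN$. Every compatible $h$ starting from $h^+$ then satisfies
\[
h(x_{j+1},N)\geq h^+(x_j)+r_{(j+1)p}-r_{jp}\geq r_{(j+1)p}+jl.
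\]
So $h(\cdot,N)+l$ satisfies \eqref{eq:tips} and is at least $h^+$. Hence $A_+\geq e^{-\tau L-o(L)}$.

\emph{The bound on $A_-$.} Take $h^-(x)=\lfloor kx/M\rfloor$. Choose $t<t'<J(s)$ and put $\pi'(x,y)=kx/M-t'y$. As in \eqref{eq:coercive}, $g(w)\leq\pi'(w)-c_0|w|$ for $w\geq0$ and large $L$.

Fix a small $\ep>0$. For $|w|\leq M+N$, the number $I(w,g(w)+\ep L)$ is at least a positive constant times $L$. So by Proposition \ref{prop:LD}(a) and Lemma \ref{lem:HL}(b), the following holds with probability tending to one. In all rectangles of the cylinder of width at most $M$ we have $G(u,v)\leq g(v-u)+\ep L$, and $D(h)\leq\ep L$ for all compatible $h$.

On this event let $h$ be compatible and start from $h^-$. Let $v=(x,y)$ maximize $h-\pi'$ on the cylinder. In the rectangle $R=[(x-M,0),v]$ there is $u\in\pa R$ with
\[
(h-\pi')(v)\leq(h-\pi')(u)-c_0|v-u|+2\ep L.
\]
By maximality $|v-u|\leq2\ep L/c_0<M$. So $u$ is on the bottom side, and the maximum is at most $2\ep L$. Therefore, for small $\ep$, large $L$ and all $x'$,
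\[
h(x',N)\leq kx'/M-t'N+2\ep L\leq h^-(x')-l.
\]
Hence $A_-\geq1-o(1)$, and Lemma \ref{lem:trace} completes the proof.
\end{proof}

\subsection{Proofs of the Theorems}

\begin{proof}[Proof of Theorems \ref{thm:Z} and \ref{thm:shape}]
For $U\subset X$ and $\ep>0$, equation \eqref{eq:count} gives
\begin{align*}
W\{\omega\in\Omega(k,l):h_L\in U\}\leq{}&e^{\ep L}\,\PP\big(\text{some compatible }\omega\in\Omega(k,l)\text{ has }h_L\in U\big)\\
&+2^{M+N}\,\PP(\cN\geq e^{\ep L}).
\end{align*}
By Lemma \ref{lem:count} the last term decays faster than any exponential. By Proposition \ref{prop:upper}, $S\geq\tau$ on $X$ and $S>\tau$ off $\cM$.

A finite cover of $X$ now gives $\cZ\leq e^{-\tau L+o(L)}$. Together with Proposition \ref{prop:lower} and \eqref{eq:gauge}, this proves Theorem \ref{thm:Z}. For open $V\supset\cM$, a finite cover of $X\setminus V$ shows that the configurations with $h_L\notin V$ have total weight at most $e^{-(\tau+c_0)L}$. This proves the first part of Theorem \ref{thm:shape}.

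Any limit law of $h_L$ is supported on $\cM$ and is invariant under translations. For a generic slope the torus acts transitively on $\cM$, so the limit law is the uniform one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $\mu$ be a subsequential local limit. It is a translation invariant Gibbs measure. Let $(\hat s,\hat t)$ be the slope of the ergodic component of a sample. By the ergodic theorem and the Lipschitz property, $(h(nw)-h(0))/n\to\hat sx-\hat ty$ almost surely for $w=(x,y)$.

We first show that $\hat t\leq J(\hat s)$. Give a compatible pair $(\xi,\omega)$ of coins and configuration the probability $\PP(\xi)/\cZ$. Then $\omega$ has law $\PP_L$. The law of $\xi$ has density at most $2^{M+N}/\cZ\leq e^{CL}$ with respect to $\PP$, so negligible events remain negligible.

Fix an integer vector $w\geq0$, and consider the fraction of points $u$ of the torus with $G(u,u+w)<g(w)-\ep|w|$. Each coin affects boundedly many $u$. By the bounded differences inequality, a fixed deviation of this fraction from its $\PP$-mean is negligible. Lemma \ref{lem:HL}(a) and translation invariance give
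\[
\mu\big(h(w)-h(0)<g(w)-\ep|w|\big)\leq\PP\big(G(w)<g(w)-\ep|w|\big).
\]
By \eqref{eq:lln} and continuity, almost surely $\hat sx-\hat ty\geq g(x,y)$ for all $x,y\geq0$. Taking $(x,y)=(J'(\hat s),1)$ gives $\hat t\leq J(\hat s)$.

Now sample $\omega$ from $\PP_L$ and choose an element of $\cM$ nearest to $h_L$. Pick a uniform point $v$ of the lattice torus, and let $\chi\in\{+,-\}$ record which stripe of this element contains $v/L$. Along a further subsequence, $\chi$ and the configuration seen from $v$ converge jointly in law. In the limit the configuration has law $\mu$, and $\chi=-$ with probability $\lambda$.

The conditional laws given $\chi$ are translation invariant, since a unit shift of $v$ changes $\chi$ with probability $O(1/L)$. Summing increments of $h$ across a stripe and using Theorem \ref{thm:shape}, we see that their mean slopes are $(\rho_\pm,J(\rho_\pm))$. Writing $\EE_\pm$ for the conditional expectations, we have
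\[
J(\rho_\pm)=\EE_\pm\hat t\leq\EE_\pm J(\hat s)\leq J(\EE_\pm\hat s)=J(\rho_\pm).
\]
By strict concavity, $(\hat s,\hat t)=(\rho_\pm,J(\rho_\pm))$ almost surely on $\{\chi=\pm\}$. The ergodic components of $\mu$ are pure states, so the uniqueness theorem of \cite{A3} identifies them with $\mu_{\rho_\pm}$.
\end{proof}

\begin{remark}\label{rem:diag}
The event $G(n,n)=0$ corresponds to domain wall boundary conditions. In our normalization, the asymptotics of Bleher and Liechty \cite{BL} for that partition function give $\PP(G(n,n)=0)=\kappa^{-n+o(n)}$. This agrees with $I((1,1),0)=\log\kappa$. Suppose that $s=t\in(0,1)$, that $M/N$ is a fixed rational number, and that $k/M=l/N$ exactly. Then the minimizer is parallel to $(1,1)$, the rectangles in Proposition \ref{prop:lower} are squares, and $r_i=0$. Using \cite{BL} in place of Proposition \ref{prop:LD}(b), we obtain Theorems \ref{thm:Z} and \ref{thm:shape} in this case too. Both stripes are then frozen.
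\end{remark}

\section{Solutions to the Variational Problem}\label{sec:phase}

\subsection{The Phase Diagram}
Fix $\alpha$ and $\beta$ and let the slope vary. Where $\gamma=(x,y)$ satisfies \eqref{eq:cone} strictly, $\tau_\gamma$ is an analytic function of $(s,t)$. Integration gives
\[
\tau_\gamma=x\,H(\rho_+|\rho_-)-y\,H\big(J(\rho_+)|J(\rho_-)\big),\qquad
\nabla_{(s,t)}\tau_\gamma=(x,-y)\,\log\frac{\rho_+(1-\rho_-)}{\rho_-(1-\rho_+)},
\]
where $H(\cdot|\cdot)$ is the relative entropy of Bernoulli distributions. Distinct primitive vectors have distinct gradients. So two of them can tie only along analytic curves, and $\nabla\tau$ jumps when the minimizer changes across such a curve.

Slopes which are not regular lie on the countably many lines where equality holds in \eqref{eq:cone} for some $\gamma$. Thus all slopes outside countably many analytic curves are generic. By \eqref{eq:coercive} only finitely many vectors compete near a given slope. Since each $\tau_\gamma$ is lower semicontinuous, the generic slopes with a given minimizer form an open set.

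\begin{remark}
Regularity cannot be omitted from Theorem \ref{thm:Z}. At a slope which is not regular, a small decrease of $t$ makes the cost of every minimizer infinite, and $\tau$ jumps up. A small increase of $t$ lowers these costs. Approaching through regular slopes from the two sides, we get sequences $(k,l)$ with different terms of order $L$.
\end{remark}

\subsection{The Cost Near the Critical Line}
Fix $s\in(0,1)$, and put $\delta=J(s)-t$ and $\vartheta=\beta J'(s)/\alpha$. The number $\vartheta$ is the rotation number on the torus of the characteristics of the Burgers type equation at density $s$.

\begin{lemma}\label{lem:near}
Let $\gamma=(p\alpha,q\beta)$ with $q\geq1$, and put $R^2=\delta+(p/q-\vartheta)^2$. Then $\tau_\gamma\geq c_0\,qR^3$. If $R$ is small enough, then also $\tau_\gamma\leq CqR^3$, and \eqref{eq:cone} is strict. The constants do not depend on $\delta,p,q$.
\end{lemma}

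\begin{proof}
We may assume $\tau_\gamma<\infty$. Then $x/y$ is the slope of a chord of $J$, so $R$ is bounded. With $z=\rho-s$,
\[
\frac{\bp(\gamma)-\pi_\rho(\gamma)}{q\beta}=\delta+\frac\alpha\beta\Big(\vartheta-\frac pq\Big)z-B(z)z^2,
\]
where $B$ lies between two positive constants. Take a small constant $\ep$, give $z$ the sign of $\vartheta-p/q$, and let $\ep R\leq|z|\leq2\ep R$. Then the right side is at least $c_0R^2$, which gives the lower bound. The right side is always at most $CR^2$, and it is negative for $|z|>CR$. This gives the other statements.
\end{proof}

\subsection{Examples}

\subsubsection{Example 1}
Take the square torus $\alpha=\beta=1$ and $s+t=1$. The substitution $\rho\mapsto1-J(\rho)$ shows that $\tau_{(x,y)}=\tau_{(y,x)}$. By subadditivity $2\tau_{(x,y)}\geq(x+y)\tau_{(1,1)}$, so $(1,1)$ is the only minimizer. The stripes are diagonal, and their densities solve $J(\rho)-\rho=t-s$. As $t-s\to0$ the two phases freeze and $\tau\to\log\kappa$.

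\subsubsection{Example 2}
Let $\vartheta=p/q$ be rational, in lowest terms, and let $\delta\to0$. By Lemma \ref{lem:near} the vector $(p\alpha,q\beta)$ costs $O(\delta^{3/2})$. A vector which costs no more must have bounded denominator and $R\to0$. So for small $\delta$ the slope is generic, the minimizer is $(p\alpha,q\beta)$, and $\tau\asymp\delta^{3/2}$.

The derivative $J'$ takes all values in $(1/\kappa,\kappa)$. Therefore every primitive vector $(x,y)$ with $x,y>0$ and $1/\kappa<x/y<\kappa$ is the winding of the limit shape on a nonempty open set of slopes. On any torus there are infinitely many striped phases.

\subsubsection{Example 3}
Let $\vartheta$ be badly approximable, so that $|p/q-\vartheta|\geq c_0/q^2$ for all $p,q$. Lemma \ref{lem:near} gives
\[
\tau_\gamma\geq c_0\max\big(q\,\delta^{3/2},\,q^{-5}\big).
\]
The denominators of consecutive convergents of $\vartheta$ have bounded ratios. So some convergent has $q\asymp\delta^{-1/4}$, and it costs $O(\delta^{5/4})$. Hence for small $\delta$ the slope is regular, and every minimizer satisfies
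\[
\tau\asymp\delta^{5/4},\qquad q\asymp\delta^{-1/4}.
\]
As the slope approaches the critical line, the two stripes wind around the torus more and more times.

\appendix

\section{The number of compatible configurations}\label{app:count}

We prove Lemma \ref{lem:count}. The proof combines an entropy estimate with the annihilation of opposite discrepancies, a standard tool for attractive systems \cite{Li}\cite{A2}. Let $p_0=\min(b_1,1-b_2)$.

A \emph{discrepancy} of two compatible configurations is an edge occupied in exactly one of them. Its sign records which one. A cell never has more outgoing than incoming discrepancies. It has fewer when two discrepancies of opposite signs enter and both single paths leave by the same edge; call this an \emph{annihilation}. On the torus every edge is incoming once and outgoing once, so there are no annihilations.

Choose $K$ so large that $K^{-1}(M+N)\log(K+2)+K\leq\ep L/4$ for large $L$. Divide every row of vertical edges and every column of horizontal edges into blocks of $K$ consecutive edges and a shorter remainder. A block is \emph{mixed} for a pair of configurations if it contains discrepancies of both signs.

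\medskip
\noindent\emph{Many configurations give many mixed blocks.}
Fix coins with $\cN\geq e^{\ep L}$, and let $\omega,\omega'$ be independent uniformly chosen compatible configurations. Any one row together with any one column determines $\omega$. So either all rows or all columns of $\omega$ have entropy at least $\ep L/2$. Suppose all rows do. By the choice of $K$, each row has at least $\ep L/4K$ blocks of entropy at least $\log(K+2)$.

If two independent samples from a law on $\{0,1\}^K$ are always comparable, then its support is a chain and its entropy is at most $\log(K+1)$. By compactness, a block of entropy at least $\log(K+2)$ is mixed with probability bounded below in terms of $K$. Taking expectations, we find a pair of compatible configurations with at least $c_0L^2$ mixed blocks in rows.

\medskip
\noindent\emph{Many mixed blocks force an annihilation.}
Cut the torus into a rectangle and fix the incoming boundary edges of two configurations. There are $4^{M+N}$ choices. Build both configurations by revealing the coins row by row, from left to right. Whether a block is mixed is known before we reveal the coins in the $K$ cells that it enters.

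For a mixed block choose discrepancies of opposite signs at positions $i<j$. Consider the following values of the coins:
\begin{itemize}
\item at $i$, single paths turn;
\item between $i$ and $j$, single paths go straight;
\item at $j$, single paths leave through the top.
\end{itemize}
Whatever enters from the left, the first discrepancy is carried to the cell $j$ and annihilates there. These values have conditional probability at least $p_0^{2K}$. So the probability of meeting $c_0L^2$ mixed blocks with no annihilation is at most $(1-p_0^{2K})^{c_0L^2}$.

The same argument applies to columns. Hence
\[
\PP(\cN\geq e^{\ep L})\leq2\cdot4^{M+N}(1-p_0^{2K})^{c_0L^2},
\]
which proves Lemma \ref{lem:count}. \qed

\section{A lower bound for the trace of the transfer matrix}\label{app:trace}

We prove Lemma \ref{lem:trace}. The coins of Section 2 do not preserve the order of height functions. We use a different coupling which does, and apply a fixed point argument.

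\medskip
\noindent\emph{A monotone coupling.}
Consider a row with heights $h\in\cH$ below and $h'$ above. The cell $[x-1,x]$ has bottom edge $i(x)=h(x)-h(x-1)$, right edge $j(x)=h(x)-h'(x)$ and left edge $j(x-1)$. Give this cell the label
\[
\big(1,\ h(x)\bmod k\big)\ \text{ if }i(x)=1,\qquad\big(0,\ (x-h(x))\bmod(M-k)\big)\ \text{ if }i(x)=0.
\]
Each of the $M$ labels occurs once in a period. Independently mark each label of type $1$ \emph{passive} with probability $b_1$, and each label of type $0$ passive with probability $b_2$. Mark the other labels \emph{active}.

Say that a cell is \emph{consistent} with the marks if $j(x)=i(x)$ when its label is active, and $j(x)=j(x-1)$ when its label is passive. The probability that a cell is consistent equals its stochastic weight, independently over the cells of the row.

If some label is active, there is exactly one consistent row over $h$. In it $j(x)$ is the value of $i$ in the last active cell to the left of $x$. If no label is active, both $j\equiv0$ and $j\equiv1$ are consistent, and we choose $j\equiv0$. This defines a random map $\Phi h=h-j$. Consistency of the row $j\equiv1$ does not involve the labels of type $1$, so for all $h,h'$
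\begin{equation}\label{eq:PhiT}
\PP(\Phi h=h')\geq(1-b_1^k)\,T(h,h').
\end{equation}

The map $\Phi$ is monotone. To see this, note first that any $h\leq\tilde h$ are joined by moves which raise the height by one at a single point modulo $M$. Indeed, one can always raise $h$ at a point which minimizes $h(x)-kx/M$ among those with $h(x)<\tilde h(x)$.

A move at $x$ changes the increments $(0,1)$ of the two adjacent cells into $(1,0)$ and exchanges their labels. At $x$ we have $\Phi\tilde h\geq\tilde h-1=h\geq\Phi h$. At a point not congruent to $x$, the last active cell to the left keeps its label, unless the two exchanged cells are the last two active ones. In that case $j$ changes from $1$ to $0$. So $\Phi\tilde h\geq\Phi h$ everywhere.

\medskip
\noindent\emph{Subsolutions and supersolutions.}
Let $\zeta$ consist of independent marks for $N$ rows, and put $F_\zeta h=\Phi_N\cdots\Phi_1h+l$. Define
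\[
U_+=\{\zeta:F_\zeta h\geq h\text{ for some }h\},\qquad U_-=\{\zeta:F_\zeta h\leq h\text{ for some }h\}.
\]
By \eqref{eq:PhiT}, $\PP(U_\pm)\geq(1-b_1^k)^NA_\pm$.

Every $\zeta$ belongs to $U_+\cup U_-$. Indeed, $F_\zeta$ commutes with adding $d=k(M-k)$, and $\cH$ is finite modulo this shift. So $F_\zeta^nh=h+md$ for some $h$, $n\geq1$ and $m\in\ZZ$. If $m\geq0$, the function $\max_{0\leq i<n}F_\zeta^ih$ shows that $\zeta\in U_+$. If $m\leq0$, the corresponding minimum shows that $\zeta\in U_-$.

Take two independent samples of all $MN$ marks, and change the first into the second one mark at a time. If the first is in $U_+$ and the second is in $U_-$, then some step leads from an element of $U_+$ to an element of $U_-$. Each intermediate sample has the law of $\zeta$. Let $B$ be the set of $\zeta\in U_+$ which differ in at most one mark from some $\zeta'\in U_-$. We have shown that
\begin{equation}\label{eq:pivotal}
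\PP(B)\geq\PP(U_+)\,\PP(U_-)/MN.
\end{equation}

\medskip
\noindent\emph{A fixed point.}
Let $\zeta\in B$, with $\zeta'$ as above. They agree outside one row; let $\Phi$ and $\Phi'$ be their maps in that row. Fix $h_*\in\cH$ whose $k$ unit increments in a period are consecutive. Define $F^*$ as $F_\zeta$ with $\Phi$ replaced by the pointwise median
\[
\Phi^*h=\operatorname{med}(\Phi h,\ \Phi'h,\ h_*).
\]
This is a monotone map of $\cH$. If $h$ is far below $h_*$ then $F^*h\geq F_\zeta h$. If $h$ is far above $h_*$ then $F^*h\leq F_{\zeta'}h$. Shifting the functions in the definitions of $U_\pm$ by multiples of $d$, we obtain $h_1\leq h_2$ with $F^*h_1\geq h_1$ and $F^*h_2\leq h_2$. The iterates of $h_1$ increase and stay below $h_2$, so they reach a fixed point of $F^*$.

Since $h-\Phi^*h$ takes values in $\{0,1\}$, the fixed point and its intermediate rows form the height function of some $\omega\in\Omega(k,l)$. It is consistent with $\zeta$ outside the special row. In that row, let $h$ be the lower height, and let $j$ and $j'$ be the horizontal edges produced by $\Phi$ and $\Phi'$. The horizontal edges of $\omega$ are
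\[
j^*(x)=\operatorname{med}\big(j(x),\ j'(x),\ \mathbf 1\{h(x)>h_*(x)\}\big).
\]
The function $h-h_*$ is nonincreasing on one arc of $\ZZ/M\ZZ$ and nondecreasing on the complementary arc. So the indicator changes across at most two cells.

Consider a cell other than these two and the one with the altered mark. If it is active, then $j(x)=j'(x)=i(x)$, and so $j^*(x)=i(x)$. If it is passive, none of the three arguments changes across it, and so $j^*(x)=j^*(x-1)$. Thus $\omega$ is consistent with $\zeta$ at all but at most three cells.

\medskip
\noindent\emph{Counting.}
The labels of all cells are determined by $\omega$ and by $h(0,0)$ modulo $d$. Given these and three exceptional cells, the other cells are all consistent with probability at most $p_0^{-3}W(\omega)$. Therefore
\[
\PP(B)\leq d\,(MN)^3p_0^{-3}\,\cZ.
\]
Together with \eqref{eq:pivotal} and $d\leq M^2$, this proves Lemma \ref{lem:trace}. \qed

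\end{document}
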